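\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fluct}{\operatorname{fluct}}
\newcommand{\const}{\mathrm{const.}}
\newcommand{\Lap}{\Delta}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}

\begin{document}

\title{The Hall effect in planar $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

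\begin{abstract}
We study a two-dimensional Coulomb plasma at a regular boundary point of the droplet, at any inverse temperature $\beta>0$. Every microscopic limit is invariant under translations along the boundary. Its density carries a universal double layer, decays like $x^{-\beta}e^{-2\beta x^2}$ outside the droplet, and overshoots the bulk value when $\beta>\pi/2$. For Laughlin states we obtain Wen's power law for the momentum distribution at the edge.
\end{abstract}

\maketitle

Let $n$ equal charges $\zeta_1,\ldots,\zeta_n$ be placed in the plane, subject to their logarithmic repulsion and to an external field $nQ$. At inverse temperature $\beta>0$ their joint law is
$$\frac1{Z_n}e^{-\beta H_n}\,dA^{\otimes n},\qquad H_n=\sum_{j\ne k}\log\frac1{|\zeta_j-\zeta_k|}+n\sum_{j=1}^nQ(\zeta_j),$$
where $dA=dxdy/\pi$. For large $n$ the charges fill a compact set, the droplet, with a density determined by $Q$. This note concerns the layer, a few interparticle distances thick, in which the density falls to zero.

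For $\beta=1$ the system is determinantal, and the density in the layer follows the error function \cite{HW}. For other $\beta$ our picture comes from physics. The density should depend only on the distance to the boundary. It should carry a dipole moment which is an explicit function of $\beta$, and at low temperature it should rise above its bulk value before it falls \cite{DMF,Wg,CFTW1}. The first statement is conjectured at the end of Ameur's paper \cite{A1}, where irregularities of the second kind are discussed under the name of the Hall effect. Finally, the decay outside the droplet should show an anomalous exponent \cite{CFTW2}. For the quantum Hall edge, this is the exponent of Wen's chiral Luttinger liquid \cite{We}.

We prove these statements for all $\beta>0$, except that for the overshoot we need $\beta>\pi/2$. The physical derivations take the bulk to be a screening fluid. We assume nothing about its phase, so the results also cover the low temperatures at which the plasma is expected to freeze.

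\begin{rem}
We use the normalization of \cite{A1}; many authors write $\beta$ for our $2\beta$. When $\beta=m$ is an integer and $Q=|\zeta|^2$, the law above is that of the Laughlin state at filling fraction $1/m$.
\end{rem}

\section*{Formulation of results}

Write $\Lap=\pd\bar\pd$. The equilibrium measure in potential $Q$ is $\chi_S\Lap Q\,dA$, where the compact set $S$ is the droplet; see \cite{ST}. We call $p\in\pd S$ a \emph{regular boundary point} if $\Lap Q(p)>0$ and, near $p$, the droplet is the closed region on one side of a $C^1$ arc. Let $e^{i\vartheta}$ be the outer normal at such a point, and introduce the microscopic variable $z=x+iy$ by
$$\zeta=p+e^{i\vartheta}z/\sqrt{n\Lap Q(p)}.$$
The rescaled droplet tends to the half-plane $x\le0$. Let $R_n$ be the one-point function of the rescaled system $\{z_j\}_1^n$ with respect to $dA$. In these units the equilibrium density is $1$.

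By an \emph{edge field} we mean a limit in distribution of the rescaled systems along a subsequence.

\begin{thm}\label{main}
Let $\beta>0$ and let $p$ be a regular boundary point. Every subsequence has a further subsequence along which the rescaled systems converge to an edge field and $R_n$ converges in $L^1_{\rm loc}$ to its one-point function $R$. Every edge field is invariant under the translations $z\mapsto z+iy$, $y\in\R$. The function $R=R(x)$ is positive, bounded and continuous, and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $\phi\in C_c^\infty(\R)$,
$$\lim_{L\to\infty}L\int_\R\phi(x/L)\bigl(R(x)-\1_{x<0}\bigr)\,dx=\frac14\Bigl(\frac1\beta-\frac12\Bigr)\phi'(0).$$
\item There is a constant $c>0$ such that, with $\alpha=1/50$,
$$R(x)=c\,x^{-\beta}e^{-2\beta x^2}\bigl(1+O(x^{-\alpha})\bigr),\qquad x\to+\infty.$$
\end{enumerate}
\end{thm}

Part (i) describes a double layer: the edge has no net charge, and its dipole moment is $\frac14(\frac1\beta-\frac12)$. The cut-off allows for oscillations of $R$ which die out slowly towards the bulk. Part (ii) is the asymptotic form proposed in \cite{CFTW2}. For $\beta=1$, both can be checked against $R=\frac12\operatorname{erfc}(\sqrt2x)$.

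The existence of edge fields is due to Thoma \cite{T1}, who also gave Gaussian upper bounds outside the droplet \cite{T2}. Translation invariance in the bulk was proved by Lebl\'e \cite{L}, who lists the description of the edge limits as an open problem.

The double layer forces an overshoot.

\begin{cor}\label{over}
If $\beta>\pi/2$, then every edge field has $R(x)>1$ for some $x<0$. Consequently there are $\delta>0$ and $M<\infty$ such that, for all large $n$, $R_n$ exceeds $1+\delta$ at some point of the rescaled droplet with $|z|\le M$.
\end{cor}

This covers all Laughlin states with $m\ge2$. For them, part (ii) takes the following form.

\begin{cor}\label{wen}
Let $\beta=m$ be a positive integer. For every edge field there are a unique positive measure $\nu$ on $(-\infty,0]$ and a constant $c'>0$ such that
$$R(x)=\sqrt{\frac{2m}\pi}\int e^{-2m(x-s)^2}\,d\nu(s),\qquad \nu([-s,0])\sim c's^m\quad(s\downarrow0).$$
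\end{cor}

The Gaussians in the integral are the densities of the orbitals of the lowest Landau level, and $\nu$ is the momentum distribution, that is, the distribution of their mean occupation numbers. For $m=1$ it is the Fermi step. Wen \cite{We} predicted that in general the occupation numbers vanish like $|s|^{m-1}$ at the Fermi point. Corollary \ref{wen} is this law in integrated form.

We also determine the large-scale fluctuations of an edge field $\{z_j\}$. For a real $g\in C_c^\infty(\C)$, put $\fluct g=\sum g(z_j)-\int_{x<0}g\,dA$. Let $g^S$ be the bounded continuous function which equals $g$ for $x\le0$ and is harmonic for $x>0$, and set
$$e_g=\Bigl(\frac1\beta-\frac12\Bigr)\int_{x<0}\Lap g\,dA,\qquad v_g=\frac1{4\beta}\int_\C|\nabla g^S|^2\,dA.$$

\begin{thm}\label{gff}
Let $g_L(z)=g(z/L)$. For every $\beta>0$ and every edge field, as $L\to\infty$,
$$\E\fluct g_L=e_g+O(L^{-\alpha}),\qquad \log\E\, e^{\fluct g_L}=e_g+\tfrac12v_g+O(L^{-\alpha}).$$
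In particular, $\fluct g_L$ converges in distribution to the normal law with mean $e_g$ and variance $v_g$.
\end{thm}

The part of $v_g$ which comes from $x>0$ equals
$$\frac1{8\pi^2\beta}\iint\frac{(g(iy)-g(iy'))^2}{(y-y')^2}\,dy\,dy'.$$
This is a weak form of Jancovici's inverse square law for correlations along the edge \cite{J}. For general $\beta$, Gaussian field convergence was known at the boundary on the macroscopic scale \cite{LS}, and on smaller scales in the bulk \cite{LS,BBNY,S}.

\smallskip

Our standing assumptions are that $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, that $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$, and that $Q$ is $C^\infty$ in a neighbourhood of $S$. Nothing is assumed about the topology of $S$ or about its boundary away from $p$.

As for notation, $\D_r(a)$ is the disc with centre $a$ and radius $r$, $\D_r=\D_r(0)$, and $x_+=\max(x,0)$. Vector fields are identified with complex functions. The symbol $\iint_{\ne}$ means that the diagonal is omitted. We fix $\chi\in C_c^\infty(\D_2)$ with $\chi=1$ on $\D_1$ and put $\chi_\rho(z)=\chi(z/\rho)$. We also fix a smooth radial $\eta\ge0$ with $\int\eta\,dA=1$, supported in $\D_1$ and vanishing near $0$.

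\section*{Proofs of the main results}

We first use Lagrange polynomials to bound the electrostatic potential up to the edge (Lemmas \ref{lag}--\ref{mom}). This gives the translation invariance (Lemma \ref{inv}). Next we show that the plasma supports no mean shear stress (Lemma \ref{shear}). With this information Ward's identity can be solved (Lemmas \ref{ward} and \ref{mean}).

We work in the variable $z$. Put $V(z)=nQ(\zeta)$, let $S_n$ be the rescaled droplet and $S_n^k$ its $k$-neighbourhood, and let $\mu_n=\chi_{S_n}\Lap V\,dA$. This measure has mass $n$. The function $\Lap V$ is bounded within distance $c\sqrt n$ of $S_n$ and tends to $1$ in $C^\infty_{\rm loc}$. By Frostman's conditions \cite{ST},
$$V=\check V+\omega,\qquad \check V(z)=\int\log|z-a|^2\,d\mu_n(a)+\const,$$
where $\omega=0$ on $S_n$ and $\omega\ge0$ almost everywhere. Since $\Lap\omega$ is bounded near $S_n$, Harnack's inequality gives $\omega\le C$ on $S_n^3$, as well as local compactness. A local limit of $\omega$ has Laplacian $\1_{x>0}$ and vanishes for $x<0$. Hence $\omega\to2x_+^2$ locally uniformly.

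Let $H=\sum_{j\ne k}\log(1/|z_j-z_k|)+\sum V(z_j)$. We consider perturbed ensembles, with density proportional to $\exp(-\beta H+\sum f(z_j))$. Given a large number $L$, two kinds are allowed:
\begin{enumerate}[label=(\alph*)]
\item $n$ particles, and $f=\lambda g_L$ with $0\le\lambda\le1$ and a fixed $g\in C_c^\infty(\C)$;
\item $n-1$ particles, and $f=\beta\log|z-w|^2$ with $\re w=L$.
\end{enumerate}
Case (b) is the original system conditioned on having a particle at $w$. We write the proofs for $w=L$; for other $w$ one moves the origin along the imaginary axis. In both cases, for large $n$,
\begin{gather}
\Lap f\ge-C,\qquad f(a)-f(b)\le C\log(2+|a-b|)\quad(a\in\C,\ b\in S_n^3),\label{f1}\\
|\nabla f|\le C/|z-L|,\qquad|\nabla^kf|\le C_k(L+|z|)^{-k}\quad(x\le L/2,\ k\ge1).\label{f2}
\end{gather}

From now on $\E$ is expectation in such an ensemble, $\varrho_1,\varrho_2$ are its first two correlation functions, and $X=\sum\delta_{z_j}$. Constants $C,c$ do not depend on $n$, $L$, $\lambda$ or $w$. All estimates hold for $n\ge n_0$. Here $n_0$ may depend on $L$ and on a compact set containing the base points and supports in question, while the constants do not depend on that set. By $o(1)$ we mean a term which tends to $0$ as $n\to\infty$ with these data fixed, uniformly in $\lambda$ and locally uniformly in $w$.

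If $P$ is a polynomial and $G=|P|^{2\beta}e^{-\beta V+f}$, then $\Lap\log G\ge-C$ within distance $c\sqrt n$ of $S_n$. Therefore, in that region,
\begin{equation}\label{sm}G(z)\le C\int_{\D_1(z)}G\,dA.\end{equation}
By integration, the same holds for $\varrho_1$, and for $\varrho_2$ in each variable. Put
$$\Lambda_j(z)=\prod_{k\ne j}\Bigl|\frac{z-z_k}{z_j-z_k}\Bigr|^{2\beta}e^{-\beta(V(z)-V(z_j))+f(z)-f(z_j)}.$$
For $f=0$ this is $|\ell_j|^{2\beta}$, where $\ell_j$ is the weighted Lagrange polynomial. The first lemma is a weighted form of \cite[Lemma 2]{A1}.

\begin{lem}\label{lag}
For measurable $\phi_1,\phi_2\ge0$,
$$\E\sum_j\phi_1(z_j)\int\phi_2\Lambda_j\,dA\le\int\phi_1\,dA\int\phi_2\varrho_1\,dA.$$
\end{lem}

\begin{proof}
Moving $z_j$ to $z$ multiplies the density of the ensemble by $\Lambda_j(z)$. Now interchange the roles of $z_j$ and $z$.
\end{proof}

\begin{lem}\label{count}
Let $N(a)=X(\D_1(a))$. For all $a$ within distance $c\sqrt n$ of $S_n$ we have $\E[N(a)4^{\beta N(a)}]\le C$ and $\varrho_1(a)\le C$.
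\end{lem}

\begin{proof}
Let $z_j\in\D_1(a)$. By Jensen's formula, the mean of $\log\Lambda_j$ over a circle about $z_j$ with radius in $[4,5]$ is at least $2\beta(N(a)-1)\log2-C$. Hence $\int_{\D_6(a)}\Lambda_j\,dA\ge c\,4^{\beta N(a)}$, and Lemma \ref{lag} gives
\begin{equation}\label{dbl}\E\bigl[N(a)4^{\beta N(a)}\bigr]\le C\sup_{|b-a|\le7}\E N(b).\end{equation}
The function $t\mapsto t4^{\beta t}$ is convex. So if $\E N(a)$ exceeds a suitable constant, there is a point $b$ within distance $7$ such that $\E N(b)\ge2\E N(a)$. After $O(\log n)$ repetitions the expectation would exceed $n$. Thus $\E N$ is bounded, after a decrease of $c$. The claims follow from \eqref{dbl} and \eqref{sm}.
\end{proof}

Let $\log_\eta=\eta*\log|\cdot|^2$. This function is smooth, majorizes $\log|z|^2$, and equals it for $|z|\ge1$. Define the smeared potential
$$v(z)=\sum_j\log_\eta(z-z_j)-\check V(z),\qquad\Lap v=\eta*X-\mu_n.$$

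\begin{lem}\label{pot}
Let $\re o\le0$ and write $\jb z=2+|z-o|$. There is a random variable $T\ge\log2$ with $\E e^T\le C$ such that almost surely, for all $z\in\C$ and all $j$,
$$|v(z)-v(o)|\le C(T+\log\jb z),\qquad\omega(z_j)\le C(T+\log\jb{z_j}).$$
\end{lem}

\begin{proof}
Define $T$ by
$$e^T=2+\sum_j\jb{z_j}^{-3}\int_{S_n^3}\jb z^{-3}\Lambda_j(z)\,dA(z).$$
Lemmas \ref{lag} and \ref{count} give $\E e^T\le C$. By \eqref{sm},
$$\log\Lambda_j(z)\le T+3\log\jb z+3\log\jb{z_j}+C,\qquad z\in S_n^2.$$
Put $u_j=\sum_{k\ne j}\log|\cdot-z_k|^2-\check V$. Using \eqref{f1} and the bound on $\omega$, we obtain
$$u_j(z)\le u_j(z_j)-\omega(z_j)+C(T+\log\jb z+\log\jb{z_j}),\qquad z\in S_n^2.$$
We have $u_j(z_j)\le v(z_j)+C$, and $\check V-\eta*\check V$ is bounded. Convolving with $\eta$, we therefore find a constant $A\ge1$ such that
\begin{equation}\label{top}v(z)\le v(z_j)-\omega(z_j)+A(T+\log\jb z+\log\jb{z_j}),\qquad z\in S_n.\end{equation}
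So $v$ is nearly maximal at every particle. We convert this into a two-sided bound by using the maximum principle twice.

Let $A'>A+1$ be a constant to be chosen. Let $B$ be the convolution of $\log|\cdot|^2$ with the uniform probability measure on the disc of radius $\sqrt{2A'}$ centred at $o-\sqrt{2A'}-1$. For large $n$ this disc lies in $S_n$, and $A'\Lap B\le\frac12$ is dominated by the density of $\mu_n$ there. Also $B=2\log\jb z+O(1)$, with a bound depending on $A'$.

Let $m_0=\max_{S_n}(v-AB)$. The function $v-AB$ is subharmonic outside $S_n$ and tends to $-\infty$ at infinity. Hence
$$W:=m_0+AB-v\ge0\quad\text{in }\C.$$
Applying \eqref{top} at a point where $m_0$ is attained gives
\begin{equation}\label{atp}W(z_j)+\omega(z_j)\le AT+3A\log\jb{z_j}+O(1).\end{equation}
This proves the assertion about $\omega(z_j)$.

Next we claim that there is a constant $C_1$, independent of $A'$, such that
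\begin{equation}\label{har}W(z)\le C_1(W(a)+1)\quad\text{when }|z-a|\le1.\end{equation}
Indeed, in $\D_4(a)$ the function $W$ is the sum of a nonnegative harmonic function, a bounded function, and the Green potentials of the charges $\eta(\cdot-z_k)$. If $|z_k-a|\ge5/2$, the $k$th potential is harmonic in $\D_{3/2}(a)$ and obeys Harnack's inequality. Otherwise it lies between two positive constants on $\D_1(a)$. This proves \eqref{har}.

Take $A'=2AC_1+A+2$. Outside the closed unit discs about the particles, $W-A'B$ has Laplacian $\mu_n-(A'-A)\Lap B\ge0$. It tends to $-\infty$ at infinity, since $v\ge-\log|z|^2-O(1)$ there. Its maximum is thus attained within distance $1$ of a particle. By \eqref{atp} and \eqref{har}, this maximum is at most $CT$. We conclude that $0\le W\le C(T+\log\jb z)$, which proves the assertion about $v$.
\end{proof}

It is convenient to flatten the background. Let $\mu_0=\1_{x<0}\,dA$. Let $\mu$ equal $\mu_0$ on $\D_{M_n}$ and $\mu_n$ elsewhere, where $M_n\to\infty$ so slowly that the logarithmic potential of $\mu-\mu_n$ tends to zero locally uniformly. Put
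$$q=X-\mu,\qquad u(z)=\int\log|z-a|^2\,dq(a),\qquad\Gamma(z)=\log\frac1{|z|}.$$
Then $\Lap u=q$, and
\begin{equation}\label{split}H=\iint_{\ne}\Gamma(a-b)\,dq(a)dq(b)+\int(2x_+^2+\eps_n)\,dX+\const\end{equation}
Here $\eps_n\to0$ locally uniformly, and $\Lap\eps_n=\Lap V-1$ on $\D_{M_n}$. Hence $\eps_n\to0$ in $C^\infty_{\rm loc}$.

\begin{lem}\label{mom}
For $a,b$ in a fixed compact set,
$$\varrho_1(a)+\varrho_2(a,b)\le Ce^{-c(\re a)_+^2},\qquad\E|u(a)-u(b)|^2\le C\log^2(2+|a-b|).$$
\end{lem}

\begin{proof}
Let $o$ be the point of $\{\re z\le0\}$ nearest to $a$, and let $x=|a-o|$. By Lemma \ref{pot}, a particle in $\D_1(a)$ forces $T\ge cx^2-C$. The first estimate now follows from \eqref{sm}, Lemma \ref{count} and H\"older's inequality.

Put $\delta=2+|a-b|$. We claim that $|v(a)-v(b)|\le C(T+\log\delta)$. For $x\le10\delta$ this is contained in Lemma \ref{pot}, so suppose that $x>10\delta$. If $\D_{x/2}(a)$ contains a particle, then $x^2\le CT$, and Lemma \ref{pot} again gives the claim. If not, $v$ is harmonic in $\D_{x/3}(a)$. The gradient estimate for harmonic functions then gives the bound $C\delta(T+\log x)/x\le C(T+\log\delta)$.

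Finally, up to a constant and a term $o(1)$, the difference $u(z)-v(z)$ is a sum of logarithmic singularities from the particles in $\D_1(z)$. Its second moment is bounded, by the first estimate.
\end{proof}

Lemma \ref{mom} has three consequences which we use repeatedly. First, for compactly supported kernels $K$,
\begin{equation}\label{E1}\E\iint_{\ne}|K|\,d|q|\,d|q|\le C\iint|K|\,dA\,dA.\end{equation}
Second, let $\phi$ be smooth, harmonic outside a disc, and zero at infinity. Then $\int\phi\,dq=\int u\Lap\phi\,dA$ and $\int\Lap\phi\,dA=0$, so
\begin{equation}\label{E2}\E\Bigl|\int\phi\,dq\Bigr|\le C\int|\Lap\phi|\log(2+|z|)\,dA.\end{equation}
Third, call a smooth kernel $K(a,b)$ \emph{admissible} if, in each variable, it is harmonic outside a fixed disc and tends to zero at infinity together with its derivatives. Then $\Lap_a\Lap_bK$ has compact support and integrates to zero in each variable. Hence
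$$\iint K\,dq\,dq=-\frac12\iint\Lap_a\Lap_bK\cdot(u(a)-u(b))^2\,dA\,dA,$$
and
\begin{equation}\label{E3}\E\Bigl|\iint K\,dq\,dq\Bigr|\le C\|K\|,\qquad\|K\|:=\iint|\Lap_a\Lap_bK|\log^2(2+|a-b|)\,dA\,dA.\end{equation}

In kernels we abbreviate $d=a-b$ and $\delta\psi=\psi(a)-\psi(b)$. We put $\kappa(z)=\int_{|a|>|z|}\eta\,dA$. This function is smooth, equals $1$ near $0$, and vanishes for $|z|\ge1$. For a vector field $\psi$ we write $\pd_\psi=\sum_j\psi(z_j)\cdot\nabla_{z_j}$.

\begin{lem}\label{inv}
Every edge field is invariant under vertical translations.
\end{lem}

\begin{proof}
We use a form of Mermin's argument \cite{M}. Take $f=0$. Let $\psi_1=-\pd_y(x\chi)+i\pd_x(x\chi)$ and $\psi_\rho(z)=\psi_1(z/\rho)$, $\rho\ge1$. The field $\psi_\rho$ is divergence-free, tangent to the imaginary axis, and equal to $i$ on $\D_\rho$. Its flow therefore preserves both area and $\mu$.

Write $\pd_\rho=\pd_{\psi_\rho}$ and $Y_\rho=\pd_\rho H$. If $G$ is bounded and has a bounded derivative along the flow, a change of variables gives
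\begin{equation}\label{ibp}\E\,\pd_\rho G=\beta\,\E[GY_\rho].\end{equation}
For fixed $n$ this applies to $G=Y_{\rho'}$. By \eqref{split},
$$\beta\,\E[Y_\rho Y_{\rho'}]=\E\iint_{\ne}K\,dq\,dq+\E\int(\psi_\rho\cdot\nabla)(\psi_{\rho'}\cdot\nabla)(2x_+^2)\,dX+o(1),$$
where
$$K=\re\frac{\delta\psi_\rho\,\delta\psi_{\rho'}}{d^2}-\re\frac{\delta\xi}d,\qquad\xi=(\psi_\rho\cdot\nabla)\psi_{\rho'}.$$

Suppose that $\rho'=\rho$. Then $|K|\le C\rho^{-2}$, and $K=0$ unless $a$ or $b$ lies in $\D_{2\rho}$. By \eqref{E1}, the part $\kappa(d)K$ contributes $O(1)$. The part $(1-\kappa(d))K$ is admissible and vanishes on the diagonal. Applying $\Lap_a\Lap_b$ to it gives a function supported in $\D_{3\rho}\times\D_{3\rho}$ and bounded by $C\rho^{-2}(1+|d|)^{-4}$. So it contributes $O(1)$, by \eqref{E3}. The integrand of the second term is $O(x_+^2/\rho^2)$ on $\D_{2\rho}$ and zero elsewhere, so that term is $O(1/\rho)$ by Lemma \ref{mom}. Thus $\E Y_\rho^2\le C+o(1)$.

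Suppose that $\rho'\ge4\rho$. Since $\psi_{\rho'}=i$ on the support of $\psi_\rho$, both $\xi$ and the second term vanish. Moreover $K=0$ unless one point lies in $\D_{2\rho}$ and the other outside $\D_{\rho'}$. So $K$ is admissible, and $\Lap_a\Lap_bK$ is $O(\rho^{-2}\rho'^{-4})$ on a set of measure $O(\rho^2\rho'^2)$. This gives $|\E[Y_\rho Y_{\rho'}]|\le C\rho'^{-2}\log^2\rho'+o(1)$.

Now let $G=\exp(-\int\phi\,dX)$, where $0\le\phi\in C_c^\infty(\D_{\rho_0})$. For $\rho\ge\rho_0$, the function $\pd_\rho G$ is the derivative of $G$ under vertical translation of the system. Average \eqref{ibp} over $\rho=4\rho_0,\ldots,4^k\rho_0$ and apply the Cauchy--Schwarz inequality. We find that the mean of this derivative is at most $C/\sqrt k+o(1)$ in modulus. Since $k$ is arbitrary, it tends to zero. The same holds for all vertical translates of $\phi$, boundedly. Hence the Laplace functional of an edge field is invariant.
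\end{proof}

We return to the perturbed ensembles and put
$$r=L^\alpha,\qquad s=r^{20}.$$
Split $\Gamma=\Gamma^r+\Gamma_r$, where $\Gamma^r$ is the convolution of $\Gamma$ with $r^{-2}\eta(\cdot/r)$. Then $|\nabla^k\Gamma^r|\le C_k(r+|d|)^{-k}$ for $k\ge1$. The short-range part $\Gamma_r$ and the function $\Lap\Gamma^r$ are supported in $\D_r$, and
$$\nabla\Gamma_r(d)=-\kappa(d/r)\,d/|d|^2.$$
The \emph{mean shear stress} is the function $\tau$ defined by
$$\int\phi\tau\,dA=\E\iint_{\ne}\phi(a)\,\frac{\bar d}d\,\kappa(d/r)\,dq(a)dq(b).$$
By Lemma \ref{mom},
\begin{equation}\label{tau}|\tau(z)|\le Cr^2e^{-cx_+^2}.\end{equation}

For $|\gamma|=1$, the linear vector field $2iz+\gamma\bar z$ is divergence-free, and its orbits are homothetic ellipses. Let $\calE_\gamma$ be the region of measure $s^2$ bounded by one of them.

\begin{lem}\label{shear}
There is a constant $C_0$ such that, if $\re o\le-C_0s$,
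$$\Bigl|\frac1{s^2}\int_{o+\calE_\gamma}\re(\gamma\tau)\,dA\Bigr|\le\frac Cr+o(1).$$
\end{lem}

\begin{proof}
The idea is to let the ellipse slip along its boundary. This shears the interior at a cost which comes only from a thin layer.

Put $s'=r^{12}$ and $t=\pm r^{-4}$. Let $\Phi$ be the time $t$ map of the linear field, centred at $o$, and let $\Phi_0$ be its linear part. Choose a cut-off $0\le\theta\le1$ which is constant on the orbits, equals $1$ on $o+\calE_\gamma$, vanishes outside its $s'$-neighbourhood, and satisfies $|\nabla^k\theta|\le C_ks'^{-k}$. By \emph{the layer} we mean the set of points within distance $Cs'$ of the boundary of the ellipse. It has measure $O(ss')$.

Independently for each $j$, move $z_j$ to $\Phi(z_j)$ with probability $\theta(z_j)$, and otherwise leave it in place. Since $\theta\circ\Phi=\theta$, this Markov kernel preserves area, and also $\mu$. If $I$ is the resulting increment of $\beta H-\sum f(z_j)$, it follows that $\E e^{-I}\le1$. Hence $\E I\ge0$.

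By \eqref{f2}, the function $f$ contributes $O(|t|s^3/L)$ to $\E I$. By \eqref{split}, the mean increment of $H$ is $\E\iint_{\ne}K[\Gamma]\,dq\,dq+o(1)$, where
\begin{align*}K[\Gamma]={}&\theta(a)\theta(b)\bigl(\Gamma(\Phi_0d)-\Gamma(d)\bigr)\\&+2\theta(a)(1-\theta(b))\bigl(\Gamma(\Phi(a)-b)-\Gamma(d)\bigr).\end{align*}

Consider first $K[\Gamma_r]$. We have
$$\Gamma_r(\Phi_0d)-\Gamma_r(d)=-t\,\kappa(d/r)\re(\gamma\bar d/d)+O(t^2)\1_{|d|<2r}.$$
In the linear term, $\theta(a)\theta(b)$ is the indicator of $a\in o+\calE_\gamma$ unless $a$ is in the layer. The second line of $K[\Gamma_r]$ vanishes unless $a$ is in the layer, and $\int|\Gamma_r|\,dA\le Cr^2$. So \eqref{E1} gives
$$\E\iint_{\ne}K[\Gamma_r]\,dq\,dq=-t\int_{o+\calE_\gamma}\re(\gamma\tau)\,dA+O(t^2s^2r^2+ss'r^2).$$
The error is $O(s^2r^{-6})$.

The kernel $K[\Gamma^r]$ is admissible. On the diagonal it is $O(\log r)$ and supported in the layer, so including the diagonal costs $O(ss'\log r)$. The function $\Lap_a\Lap_bK[\Gamma^r]$ is supported where $a,b\in\D_{Cs}(o)$, and there the weight in \eqref{E3} is $O(\log^2r)$. We expand it by the Leibniz rule.
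\begin{itemize}
\item If no derivative falls on $\theta$, the first line gives $O(|t|(r+|d|)^{-4})$, with integral $O(|t|s^2r^{-2})$.
\item If no derivative falls on $\theta$, the second line gives $O(r^{-4})$ on the set where $a$ is in the layer and $b$ is within distance $r$ of $a$ or $\Phi(a)$, and zero elsewhere. The integral is $O(ss'r^{-2})$.
\item The terms with $k=1,2,3,4$ derivatives on the cut-offs have integrals of order at most
$$\frac{s^2}{s'r},\qquad\frac{s^2\log r}{s'^2},\qquad\frac{s^3}{s'^3},\qquad\frac{s^4\log r}{s'^4}.$$
\end{itemize}
All of these are $O(s^2r^{-6})$. Hence $\|K[\Gamma^r]\|\le Cs^2r^{-6}\log^2r$.

The inequality $\E I\ge0$, for both signs of $t$, now bounds the average in the lemma by $C(r^{-2}\log^2r+s/L)+o(1)$.
\end{proof}

For a vector field $\psi$, define
\begin{align*}\calL(\psi)&=\int4x_+\re\psi\,dX-\int\psi\cdot\nabla u\,d\mu_0,\\
\calM(\psi)&=\Bigl(\frac1\beta-\frac12\Bigr)\int\dv\psi\,d\mu_0+\frac1\beta\int\psi\cdot\nabla f\,d\mu_0.\end{align*}

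\begin{lem}\label{ward}
Let $\rho\ge L$. Suppose that $\psi\in C_c^\infty(\D_\rho)$ and $|\nabla^k\psi|\le C_k\rho^{-1-k}$ for $k\ge0$. Then
$$|\E\calL(\psi)-\calM(\psi)|\le CL^{-\alpha}(\rho/L)^{1/2}+o(1).$$
\end{lem}

\begin{proof}
Integration by parts gives Ward's identity
$$\beta\,\E\,\pd_\psi H=\E\int(\dv\psi+\psi\cdot\nabla f)\,dX.$$
On the right we may replace $X$ by $\mu_0$. For $\dv\psi$ the error is $O(\rho^{-2}\log\rho)$, by \eqref{E2}. Split $\psi\cdot\nabla f$ with a smooth cut-off in $x$ between $L/4$ and $L/2$. By \eqref{f2} and \eqref{E2}, the left part gives an error $O(L^{-2}\log\rho)$. By \eqref{f2} and Lemma \ref{mom}, the right part gives $O(e^{-cL^2})$.

Differentiating \eqref{split} and symmetrizing, we get
$$\pd_\psi H=\calL(\psi)+\calA+\int\psi\cdot\nabla\eps_n\,dX,\qquad\calA=\iint_{\ne}\delta\psi\cdot\nabla\Gamma(d)\,dq\,dq.$$
It remains to show that
\begin{equation}\label{ani}\E\calA=\frac12\,\E\int\dv\psi\,dX+O(1/r)+o(1).\end{equation}

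The kernel $\delta\psi\cdot\nabla\Gamma^r(d)$ is admissible and vanishes on the diagonal. Applying $\Lap_a\Lap_b$ gives $O(\rho^{-2}(r+|d|)^{-4})$, supported in $\D_{2\rho}\times\D_{2\rho}$. So this part of $\E\calA$ is $O(r^{-2}\log^2r)$. For the short-range part, Taylor's formula gives
$$\delta\psi\cdot\nabla\Gamma_r(d)=-\kappa(d/r)\Bigl(\frac12\dv\psi(a)+\re\Bigl(\bar\pd\psi(a)\frac{\bar d}d\Bigr)+O(r\rho^{-3})\Bigr).$$
The remainder contributes $O(r^3/\rho)$, by \eqref{E1}. The first term is a smooth kernel with norm $O(r^{-2}\log^2r)$. Since the diagonal is omitted in $\calA$, this term contributes $\frac12\E\int\dv\psi\,dX+O(r^{-2}\log^2r)$.

The second term contributes $-\int\re(\bar\pd\psi\,\tau)\,dA$. This is a sum of two integrals $\int\phi\re(\gamma\tau)\,dA$, with $\gamma\in\{1,i\}$ and $\phi$ real, supported in $\D_\rho$, with $|\phi|\le C\rho^{-2}$ and $|\nabla\phi|\le C\rho^{-3}$. Replace $\phi$ by its average over translates by $\calE_\gamma$. By \eqref{tau} the error is $O(sr^2/\rho)$, and the integral becomes
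$$\int\phi(o)\Bigl(\frac1{s^2}\int_{o+\calE_\gamma}\re(\gamma\tau)\,dA\Bigr)dA(o).$$
The region $\re o\le-C_0s$ gives $O(1/r)+o(1)$, by Lemma \ref{shear}. The rest gives $O(sr^2/\rho)$, by \eqref{tau}. Since $sr^2/\rho\le r^{-28}$, we have proved \eqref{ani}.
\end{proof}

\begin{lem}\label{mean}
Let $\varphi,\tilde\varphi$ be real smooth functions on $\C$ with
$$|\nabla^k\varphi|+|\nabla^k\tilde\varphi|\le C_kL(L+|z|)^{-1-k},\qquad k\ge0.$$
Suppose that $\varphi$ is harmonic for $|z|>L^2$, that $\tilde\varphi$ is harmonic for $x<0$, and that $\tilde\varphi=\varphi$ on $x=0$. Put $\psi=\frac14\nabla(\varphi+\tilde\varphi)$. Then
$$\E\int\varphi\,dq=\calM(\psi)+O(L^{-\alpha})+o(1).$$
\end{lem}

\begin{proof}
Choose $M=2^kL$ in $[L^2,2L^2)$. A dyadic partition of unity writes $\chi_M\psi$ as a sum, over dyadic $\rho\ge L$, of $L/\rho$ times fields as in Lemma \ref{ward}. Also $\calM(\psi)-\calM(\chi_M\psi)=O(L/M)$. Hence
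$$\E\calL(\chi_M\psi)=\calM(\psi)+O(L^{-\alpha})+o(1).$$

We compare $\calL(\chi_M\psi)$ with $\int\varphi\,dq$. Let $\varphi^S$ equal $\varphi$ for $x\le0$ and $\tilde\varphi(-\bar z)$ for $x\ge0$. The difference $\int\varphi\,dq-\calL(\chi_M\psi)$ is the sum of the three terms
\begin{gather*}\int(1-\chi_M)\varphi\,dq,\qquad\int\chi_M(\varphi-\varphi^S-4x_+\re\psi)\,dX,\\
\int\chi_M\varphi^S\,dq+\int\chi_M\psi\cdot\nabla u\,d\mu_0.\end{gather*}
By \eqref{E2}, the first has mean $O(LM^{-1}\log M)$. In the second, Taylor's formula at $x=0$ shows that the integrand is $O(x_+^2L(L+|y|)^{-3})$. Its mean is therefore $O(1/L)$, by Lemma \ref{mom}.

The third term equals $\int u\,h\,dA$, where $h=\Lap(\chi_M\varphi^S)-\dv(\chi_M\psi\1_{x<0})$. Now
$$\Lap\varphi^S=\dv(\psi\1_{x<0})$$
in the sense of distributions. Indeed, both sides equal $\Lap\varphi$ for $x<0$, vanish for $x>0$, and have the single layer $-\frac14\pd_x(\varphi+\tilde\varphi)$ on $x=0$. So $h$ is a function of size $O(L/M^3)$, supported in $\D_{2M}$, with integral zero. By Lemma \ref{mom}, the third term has mean $O(LM^{-1}\log M)$.
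\end{proof}

We can now prove the theorems.

\begin{proof}[Proof of Theorem \ref{gff}]
The Poisson integral of $g|_{x=0}$ in the left half-plane is smooth up to the boundary. It continues harmonically to a neighbourhood of $\infty$, where it vanishes. So it has a smooth extension $\tilde g$ to $\C$ with $|\nabla^k\tilde g|\le C_k(1+|z|)^{-1-k}$.

Apply Lemma \ref{mean} in case (a), with $\varphi=g_L$ and $\tilde\varphi=\tilde g_L$. We have $\dv\psi=\Lap g_L$ for $x<0$. By Green's formula and reflection,
$$\int_{x<0}\nabla\tilde g\cdot\nabla g\,dA=\int_{x<0}|\nabla\tilde g|^2\,dA=\int_{x>0}|\nabla g^S|^2\,dA.$$
Therefore
$$\E\int g_L\,dq=e_g+\lambda v_g+O(L^{-\alpha})+o(1).$$
The left side is the derivative in $\lambda$ of the logarithm of the unperturbed mean of $\exp(\lambda\int g_L\,dq)$. Setting $\lambda=0$, respectively integrating over $0\le\lambda\le1$, we obtain the two estimates for finite $n$, up to $o(1)$. They pass to any edge field, since the estimates for $\pm2g$ give uniform integrability. Applying them to all real multiples of $g$ proves the convergence in distribution.
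\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{mom}, the rescaled systems are tight, and along a convergent subsequence $R_n$ converges weakly to the bounded one-point function $R$ of the limit. By Lemma \ref{inv}, $R$ depends only on $x$.

Taylor's formula gives quadratic polynomials $h_n$ such that $V-\re h_n\to2x^2$ locally uniformly. The function
\begin{equation}\label{Fn}F_n=R_ne^{\beta(V-\re h_n)}\end{equation}
is an average of functions $|P|^{2\beta}e^{-\beta\re h_n}$, with $P$ a polynomial. So it is logarithmically subharmonic, and it is locally bounded uniformly in $n$. Hence $F_n$ converges in $L^1_{\rm loc}$ to a logarithmically subharmonic function $F=Re^{2\beta x^2}$. Since $F$ depends only on $x$, either $F\equiv0$ or $\log F$ is a finite convex function.

Apply the first estimate of Theorem \ref{gff} to $g=\phi(x)\phi_1(y)$, with $\int\phi_1\,dy=1$. Then $e_g=(\frac1\beta-\frac12)\phi'(0)/(4\pi)$, and we obtain (i). In particular $F\not\equiv0$. So $R$ is positive and continuous, and
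\begin{equation}\label{cvx}\log R(x)+2\beta x^2\quad\text{is convex.}\end{equation}

To prove (ii), differentiate the integral which defines $R_n(w)$. With $\E$ as in case (b), we get
\begin{equation}\label{der}\pd_x\log R_n(w)=\beta\,\E\,\pd_xu(w)-4\beta L+o(1).\end{equation}
We have $L\,\pd_xu(w)=\int\varphi_*\,dq$, where $\varphi_*(z)=2L\re\frac1{w-z}$. Put
$$\varphi=\tilde\varphi=(1-\chi_{L/4}(\cdot-w))\varphi_*.$$
By Lemma \ref{mom}, replacing $\varphi_*$ by $\varphi$ changes the mean by $O(e^{-cL^2})$. Lemma \ref{mean} applies, with $\psi=\frac12\nabla\varphi$. This field is divergence-free for $x<0$, and Green's formula gives
$$\calM(\psi)=\frac12\int\nabla\varphi_*\cdot\nabla\log|z-w|^2\,d\mu_0=-\frac1{2\pi}\int_\R\frac{4L^3\,dy}{(L^2+y^2)^2}=-1.$$
Inserting this in \eqref{der}, we find that, locally uniformly in a half-plane $x\ge x_0$,
$$\pd_x\log R_n=-4\beta x-\frac\beta x+O(x^{-1-\alpha})+o(1).$$
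Integrate along horizontal segments and let $n\to\infty$. It follows that the oscillation of $\log(x^\beta F(x))$ on $[x_1,\infty)$ is $O(x_1^{-\alpha})$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{over}]
By \eqref{cvx} and (ii), $F$ is decreasing. So $R$ is decreasing for $x\ge0$. Suppose that $R\le1$ for $x<0$; then $R\le1$ everywhere. We show that $\beta\le\pi/2$.

Let $\phi_0\in C_c^\infty(\R)$ equal $1$ near $0$ and decrease with $|x|$. Apply (i) to $\phi_0$ and to $x\phi_0$. Monotone convergence gives the absolutely convergent sum rules
$$\int(R-\1_{x<0})\,dx=0,\qquad D:=\int x(R-\1_{x<0})\,dx=\frac14\Bigl(\frac1\beta-\frac12\Bigr).$$
For $0<t<1$, put $\xi(t)=\int(\1_{R>t}-\1_{x<0})\,dx$. Then $\int_0^1\xi\,dt=0$. Among all sets with the same value of $\xi$, the half-line $x<\xi$ has the smallest first moment. Hence
$$D\ge\frac12\int_0^1\xi(t)^2\,dt=\frac14\int_0^1\!\!\int_0^1(\xi(t)-\xi(t'))^2\,dt\,dt'.$$

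The function $U=\log(1/R)$ is nonnegative, and $U''\le4\beta$ by \eqref{cvx}. This implies $U'^2\le8\beta U$, so $\sqrt U$ is Lipschitz with constant $\sqrt{2\beta}$. The infimum of $U$ is $0$, and $U\to\infty$ as $x\to+\infty$. So $R$ passes through every level in $(0,1)$, and
$$|\xi(t)-\xi(t')|\ge\frac1{\sqrt{2\beta}}\Bigl|\sqrt{\log(1/t)}-\sqrt{\log(1/t')}\Bigr|.$$
The variance of $\sqrt{\log(1/t)}$ on $(0,1)$ is $1-\pi/4$. Thus $D\ge(1-\pi/4)/(4\beta)$, which is equivalent to $\beta\le\pi/2$.

If the statement about $R_n$ were false, a diagonal argument would produce an edge field with $R\le1$ for $x<0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wen}]
For $\beta=m$, the function \eqref{Fn} is an average of the squared moduli of the entire functions $P^me^{-mh_n/2}$. So $F_n(z)=\Psi_n(z,z)$, where $\Psi_n(z,z')$ is a positive semidefinite kernel, analytic in $z$ and $\bar z'$. By the Cauchy--Schwarz inequality and Montel's theorem, there is a limit kernel $\Psi$ with diagonal $F(x)$.

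An analytic kernel is determined by its diagonal, so $\Psi$ is a function of $z+\bar z'$. Hence $F((x+x')/2)$ is a positive semidefinite kernel on $\R$. By Widder's theorem \cite{Wi}, a continuous function with this property is the Laplace transform of a unique positive measure:
$$F(x)=\int_\R e^{4mxs}\,d\nu_1(s).$$
By (ii), $F(x)\sim cx^{-m}$ as $x\to+\infty$. So $\nu_1$ gives no mass to $[0,\infty)$, and Karamata's Tauberian theorem \cite[XIII.5]{F} yields $\nu_1([-s,0])\sim c\,(4ms)^m/m!$ as $s\downarrow0$. It remains to put $d\nu=\sqrt{\pi/2m}\,e^{2ms^2}d\nu_1$.
\end{proof}

\section*{Concluding remarks}

We have not shown that the edge field is unique, and the constant in Theorem \ref{main}(ii) might depend on the subsequence. Even in the bulk, uniqueness is a question about phases. Boursier and Lebl\'e \cite{BL} have recently settled it for $\beta\le1$, and whether the plasma freezes at a finite $\beta$ remains open. Our results show that the invariance, the double layer and the exponent are the same whatever the answer is.

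\smallskip

The overshoot is expected for all $\beta>1$, and our argument leaves out the range $1<\beta\le\pi/2$. The value $\pi/2$ is the best that follows from the two sum rules and \eqref{cvx}. The extremal profile is $e^{-2\beta(x-x_0)_+^2}$. Numerical studies of the oscillations at larger $\beta$ can be found in \cite{CSA}.

\smallskip

The use of Lagrange polynomials at positive temperature comes from \cite{A1}. They were combined with the maximum principle in \cite{A2}, and used to study separation and equidistribution in \cite{AR}. Lemma \ref{count} is a version of Thoma's overcrowding estimate \cite{T1}, and its proof is close to his isotropic averaging. For our purposes, Lemma \ref{pot} takes the place of the local laws of Armstrong and Serfaty \cite{AS}, which are confined to the bulk.

\smallskip

Ward's identity, with a vector field built from the harmonic extension of the test function, is the method of Ameur, Hedenmalm and Makarov \cite{AHM}. Its microscopic form, and the question of translation invariant solutions, are studied in \cite{AKM}. For $\beta\ne1$ the obstacle is the two-body term $\calA$. In \cite{LS,BBNY,S} it is controlled through expansions of the free energy. Lemma \ref{shear} does this by a local change of variables instead, which is why it can be used at a prescribed boundary point. It seems natural to try the same approach at a hard edge and at singular boundary points.

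\end{document}
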